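\documentclass[letterpaper, 12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\br}{\boldsymbol{r}}
\newcommand{\bff}{\boldsymbol{f}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{kt}{Khintchine's Theorem}
\newtheorem*{mt}{Minkowski's Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title[Khintchine's theorem on coordinate hyperplanes]{A short proof of Khintchine's theorem on translated coordinate hyperplanes}
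\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Ram\'irez showed that Khintchine's dichotomy holds on certain
  translates of coordinate hyperplanes in $\RR^d$, $d\geq 3$, and
  Ram\'irez, Simmons and S\"uess extended the divergence half to all
  translates. Both arguments are reductions to Gallagher's theorem. We
  give a direct one-page proof of the divergence half from the
  pigeonhole principle, with no overlap estimate and no zero-one law,
  and a one-paragraph proof of the estimate behind the convergence
  half. The divergence proof also covers $d=2$. With a small change it
  applies to every $C^2$ submanifold of positive dimension, affine
  subspaces included.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General setting}
For $\bv\in\RR^d$, let $\abs{\bv}$ be the supremum norm and
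$\norm{\bv}$ the distance to $\ZZ^d$ in that norm. An
\emph{approximating function} is a non-increasing map
$\psi:\NN\to[0,\infty)$, and the elements of
\[
  \cW_d(\psi)=\left\{\bv\in\RR^d : \norm{q\bv}<\psi(q)
    \textrm{ for infinitely many } q\in\NN\right\}
\]
are called \emph{$\psi$-approximable}. We write $m_k$ for
$k$-dimensional Lebesgue measure. The \emph{Diophantine type} of
$x\in\RR$ is the supremum of the $\tau$ for which $\norm{qx}<q^{-\tau}$
has infinitely many solutions.

\subsection{Foundational results}
The measure of $\cW_d(\psi)$ is decided by a single
series~\cite{Khi26}.

\begin{kt}[1926]
  For an approximating function $\psi$, the set $\cW_d(\psi)$ is null
  if $\sum\psi(q)^d$ converges, and has full measure if it diverges.
\end{kt}

Gallagher~\cite{Gal65} removed the monotonicity assumption for
$d\geq2$. In both theorems the difficulty lies in the divergence
half. The usual proofs estimate the overlaps between pairs of
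approximation sets to get positive measure, and then apply a zero-one
law to get full measure.

A submanifold of $\RR^d$ is of \emph{Khintchine type for divergence}
(or \emph{for convergence}) if the corresponding half of Khintchine's
Theorem holds for its induced measure, and of \emph{Khintchine type}
if both halves do.

\subsection{Current directions}
For non-degenerate manifolds, divergence was established by
Beresnevich, Dickinson and Velani for planar curves~\cite{BDV07}, by
Beresnevich in the analytic case~\cite{Ber12}, and by Beresnevich and
Datta in general~\cite{BD25}.

Ram\'irez~\cite{Ram15} considered the hyperplanes
$\{x\}\times\RR^{d-1}$. Using the Three Gaps Theorem and Gallagher's
theorem, he proved the divergence statement for $d\geq3$ under various
conditions on $x$ or on $\psi$. He also proved the convergence
statement for the numbers $x$ with his \emph{bounded ratio property},
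so that these give hyperplanes of Khintchine type.

Ram\'irez, Simmons and S\"uess~\cite{RSS17} then found a much shorter
reduction to Gallagher's theorem, which gives divergence on all affine
coordinate subspaces of dimension at least two. On coordinate lines,
where Gallagher's theorem is unavailable, they used ubiquity and
needed a Diophantine condition. They recorded the conjecture that all
affine subspaces are of Khintchine type for divergence.
Alvey~\cite{Alv} and Huang~\cite{Hua} confirmed this under Diophantine
conditions on the subspace.

\subsection{Our focus}
The proof in~\cite[\S2]{RSS17} is the simplest earlier proof of
Ram\'irez's divergence theorems that we know. It consists of a
pigeonhole count, a dyadic summation by parts, and an appeal to
Gallagher's theorem, which does the measure-theoretic work. Our aim is
to show that the pigeonhole principle suffices, and that neither
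Gallagher's theorem nor Khintchine's is needed. The whole argument is
Lemma~\ref{lem:dirichlet} together with~\S\ref{sec:div}.

\section{Results}

\subsection{Divergence result}

\begin{theorem}\label{thm:div}
  Let $d\geq1$, and let $\psi$ be an approximating function with
  $\sum\psi(q)^d=\infty$. Then for every $\bx\in\RR^{d-1}$ we have
  $(\bx,y)\in\cW_d(\psi)$ for almost every $y\in\RR$. In particular, if
  $d\geq2$, then
  \[
    m_{d-1}\left(\cW_d(\psi)\cap\left(\{x\}\times\RR^{d-1}\right)\right)
    =\textsc{full}\qquad\textrm{for every } x\in\RR.
  \]
\end{theorem}

\begin{remark*}
  This contains Theorems 1--4 of~\cite{Ram15}, since in each of them
  $\sum\psi(q)^d$ diverges. By Fubini's theorem it also
  contains~\cite[Theorem~1]{RSS17} and the divergence half of
  Khintchine's Theorem. (When $d=1$, the vector $\bx$ is empty and
  $\norm{q\bx}=0$.)
\end{remark*}

\subsection{Convergence result}
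Let $q_0,q_1,\dots$ be the denominators of the continued fraction
convergents of an irrational number $x$.

\begin{theorem}\label{thm:conv}
  Let $d\geq2$, and let $\psi$ be an approximating function with
  $\sum\psi(q)^d<\infty$. Then
  \[
    m_{d-1}\left(\cW_d(\psi)\cap\left(\{x\}\times\RR^{d-1}\right)\right)
    =\textsc{null}
  \]
  in each of the following cases:
  \begin{itemize}
  \item[\rm\textbf{(a)}] $x$ is any real number and
    $\sum\psi(q)^{d-1}<\infty$;
  \item[\rm\textbf{(b)}] $x$ is irrational and
    $\sum_n q_{n+1}/q_n^d<\infty$.
  \end{itemize}
  If $x$ is rational and $\sum\psi(q)^{d-1}=\infty$, then the measure
  is \textsc{full}.
\end{theorem}

\begin{remark*}
  We check in~\S\ref{sec:brp} that (b) covers all numbers with the
  bounded ratio property and all numbers of Diophantine type less than
  $d$. So Theorem~\ref{thm:conv} contains~\cite[Theorem~5]{Ram15}. For
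  type less than $d$, and for part of the boundary case, the conclusion
  is known from Huang's large sieve estimates~\cite{Hua}; see also the
  earlier dynamical work of Ghosh~\cite{Gho05}.
\end{remark*}

\subsection{Consequences for Khintchine types}
By Theorems~\ref{thm:div} and~\ref{thm:conv}, for $d\geq2$ the
hyperplane $\{x\}\times\RR^{d-1}$ is always of Khintchine type for
divergence. It is of Khintchine type when $x$ is as in
Theorem~\ref{thm:conv}(b), and it is not when $x$ is rational. This
includes Theorems (a), (b) and (c) of~\cite{Ram15}.

The proof of Theorem~\ref{thm:div} also gives the following, which
settles the conjecture in~\cite{RSS17}. It is proved last, and nothing
else depends on it.

\begin{theorem}\label{thm:manifolds}
  Every $C^2$ submanifold of $\RR^d$ of positive dimension is of
  Khintchine type for divergence.
\end{theorem}

\subsection{On the proofs}
We work on a line, where the points that are never approximated form a
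closed set $F$ whose complement is a disjoint union of intervals, the
\emph{gaps}. At every scale, the pigeonhole principle places each point
of $F$ near a fraction that lies in a gap. So $F$ is covered by short
intervals attached to the ends of the gaps. When these bounds are
integrated over all scales, each gap contributes at most its own
length. Overlaps never have to be estimated, because overlapping
intervals belong to the same gap and each gap is counted once.

Several ingredients are borrowed. The set $\cQ$ of denominators defined
below is the one studied in~\cite{Ram15}. The covering given by
Lemma~\ref{lem:dirichlet} is classical, and it is also the starting
point of the ubiquity argument in~\cite[\S4]{RSS17}. Its version for
manifolds, used in~\S\ref{sec:manifolds}, is due to Beresnevich, Lee,
Vaughan and Velani~\cite[Theorem~4]{BLVV17}. Koivusalo and
Ward~\cite{KW26} use such coverings to find holes in sets of badly
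approximable points, and deduce dimension bounds from mean porosity.
Bounding an integral by the lengths of the gaps of a closed set is
familiar from the Marcinkiewicz integral~\cite[Chapter~I]{Ste70}. The
step we have not seen elsewhere is inequality~\eqref{eqn:key} and its
integration.

\section{Mathematical preliminaries}

Given $\psi$ and a real number or vector $\bx$, put
\[
  \cQ=\cQ(\bx,\psi)=\left\{q\in\NN:\norm{q\bx}<\psi(q)\right\}.
\]
Fractions $p/q$ are never assumed to be reduced.

\subsection{The pigeonhole principle}
Theorem~\ref{thm:div} needs only the following form of Dirichlet's
theorem.

\begin{lemma}\label{lem:dirichlet}
  Let $N\in\NN$ and $t,\eta\in(0,1]$ satisfy $Nt^{d-1}\eta=1$. For
  every $(\bx,y)\in\RR^{d-1}\times\RR$ there is an integer
  $1\leq q\leq N$ with $\norm{q\bx}<t$ and $\norm{qy}<\eta$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
  In $\RR^d/\ZZ^d$, the translates of the box $[0,t)^{d-1}\times[0,\eta)$
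  by $j(\bx,y)$, $0\leq j\leq N$, have total volume $(N+1)/N>1$. So two
  of them meet. Let $q$ be the difference of their indices.
\end{proof}

\subsection{Continued fractions}
Theorem~\ref{thm:conv} uses standard facts about an irrational
$x=[a_0;a_1,a_2,\dots]$; see~\cite[Chapter~I]{Cas57}. We have
$q_{-1}=0$, $q_0=1$ and $q_{n+1}=a_{n+1}q_n+q_{n-1}$, so that
$q_{n+2}\geq 2q_n$. Moreover $\norm{q_nx}<1/q_{n+1}$, and
\begin{equation}\label{eqn:sep}
  \norm{kx}>\frac{1}{2q_{n+1}}\qquad\textrm{for } 0<k<q_{n+1}.
\end{equation}

\section{Proof of the divergence result}\label{sec:div}

\begin{proposition}\label{prop:main}
  Let $\bx\in\RR^{d-1}$, let $\psi\leq1$ be an approximating function,
  and let
  \[
    F=F(\psi)=\left\{y\in\RR/\ZZ : \norm{q(\bx,y)}\geq\psi(q)
      \textrm{ for all } q\in\NN\right\}.
  \]
  Then $m_1(F)\sum_{q\leq M}\psi(q)^d\leq 2d$ for every $M\in\NN$.
\end{proposition}

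\begin{proof}[\textbf{Proof}]
  We may set $\psi(q)=0$ for $q>M$, since this only enlarges $F$, and
  we may assume that $F$ is not empty. The complement of $F$ is the
  union of the finitely many open arcs with center $p/q$ and radius
  $\psi(q)/q$, where $q\in\cQ$. Call its connected components
  \emph{gaps}. For a gap $G$, let $q_G$ be the least $q\in\cQ$ such
  that $G$ contains a point $p/q$. Then $G$ contains the whole arc
  around that point, and the gaps are disjoint, so
  \begin{equation}\label{eqn:gaps}
    \sum_G \frac{2\psi(q_G)}{q_G}\leq\sum_G m_1(G)\leq 1.
  \end{equation}

  For $0<t<1$, let $N(t)$ be the number of $q$ with $\psi(q)>t$. By
  monotonicity these are exactly the $q\leq N(t)$. We claim that
  \begin{equation}\label{eqn:key}
    m_1(F)\,t^{d-1}N(t)\leq 1+\sum_{G\,:\,\psi(q_G)>t}\frac{2}{q_G}.
  \end{equation}
  This is clear if $t^{d-1}N(t)\leq1$. Otherwise put
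  $\eta=1/(t^{d-1}N(t))$ and let $y\in F$. Lemma~\ref{lem:dirichlet}
  gives a fraction $p/q$ within $\eta/q$ of $y$ such that
  $\norm{q\bx}<t<\psi(q)$. Thus $q\in\cQ$, and $p/q$ lies in a gap $G$
  with $q_G\leq q$. It follows that $\psi(q_G)>t$ and that $y$ is within
  $\eta/q_G$ of $G$. But $y\notin G$, and the points \emph{outside} the
  arc $G$ that are this close to it have measure at most $2\eta/q_G$.
  Hence
  \[
    m_1(F)\leq\sum_{G\,:\,\psi(q_G)>t}\frac{2\eta}{q_G},
  \]
  and dividing by $\eta$ gives~\eqref{eqn:key}.

  Now integrate~\eqref{eqn:key} over $0<t<1$. Each $q$ is counted by
  $N(t)$ for $t<\psi(q)$, and each $G$ appears on the right for
  $t<\psi(q_G)$. So
  \[
    m_1(F)\sum_{q\leq M}\frac{\psi(q)^d}{d}
    \leq 1+\sum_G\frac{2\psi(q_G)}{q_G},
  \]
  which is at most $2$ by~\eqref{eqn:gaps}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:div}}]
  For $n\in\NN$ let $\psi_n=\min\{\psi,1/n\}$. The series
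  $\sum_q\psi_n(q)^d$ still diverges, so $F(\psi_n)$ is null by
  Proposition~\ref{prop:main}. Suppose that $y$ is irrational and
  $(\bx,y)\notin\cW_d(\psi)$. Only finitely many $q$ satisfy
  $\norm{q(\bx,y)}<\psi(q)$, and for each of them
  $\norm{q(\bx,y)}>0$. So, modulo $1$, the point $y$ lies in
  $F(\psi_n)$ for some $n$. Such $y$ therefore form a null set. The
  statement about hyperplanes follows from Fubini's theorem.
\end{proof}

\section{Proof of the convergence result}

\subsection{A counting lemma}

\begin{lemma}\label{lem:count}
  Let $d\geq2$, let $x$ be irrational, and let $\psi\leq1$ be an
  approximating function tending to $0$. Then
  \[
    \sum_{q\in\cQ(x,\psi)}\psi(q)^{d-1}
    \leq 5\sum_{q\in\NN}\psi(q)^d+5\sum_{n\geq0}\frac{q_{n+1}}{q_n^d}.
  \]
\end{lemma}

\begin{proof}[\textbf{Proof}]
  The $q$ with $\psi(q)>0$ are partitioned into the finite intervals
  \[
    I_n=\left\{q\in\NN : 1/q_{n+1}<\psi(q)\leq 1/q_n\right\},
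    \qquad n\geq0.
  \]
  Cut each non-empty $I_n$ into blocks of $q_{n+1}$ consecutive
  integers, the last one possibly shorter, and consider a block with
  least element $a$. By~\eqref{eqn:sep}, the points $qx$ coming from
  this block are more than $1/(2q_{n+1})$ apart modulo $1$. So at most
  $4q_{n+1}\psi(a)+1\leq5q_{n+1}\psi(a)$ of them have
  $\norm{qx}<\psi(a)$, and the block contributes at most
  $5q_{n+1}\psi(a)^d$ to the left-hand side. For the first block of
  $I_n$, this is at most $5q_{n+1}/q_n^d$. For any other block, it is at
  most $5$ times the sum of $\psi(q)^d$ over the preceding block.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:conv}}]
  After changing finitely many values we may assume $\psi\leq1$. If
  $(x,\by)\in\cW_d(\psi)$, then $\norm{q\by}<\psi(q)$ for infinitely
  many $q\in\cQ(x,\psi)$. For each $q$, this inequality defines a subset
  of $[0,1)^{d-1}$ of measure at most $(2\psi(q))^{d-1}$. By the
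  Borel--Cantelli Lemma, the measure in the theorem is null whenever
  $\sum_{q\in\cQ(x,\psi)}\psi(q)^{d-1}$ converges. Convergence is
  immediate in case~(a), and follows from Lemma~\ref{lem:count} in
  case~(b).

  Finally, let $x=a/b$ with $b\in\NN$, and suppose that
  $\sum\psi(q)^{d-1}$ diverges. By monotonicity, so does
  $\sum_k\psi(bk)^{d-1}$. Theorem~\ref{thm:div} in dimension $d-1$ and
  Fubini's theorem show that, for almost every $\by$,
  \[
    \norm{bk(x,\by)}=\norm{k(b\by)}<\psi(bk)
  \]
  for infinitely many $k$.
\end{proof}

\subsection{Comparison with the bounded ratio property}\label{sec:brp}
If $x$ has Diophantine type less than $d$, then for some $\sigma<d$ and
all large $n$ we have $q_{n+1}<\norm{q_nx}^{-1}\leq q_n^\sigma$. Since
$q_n$ grows at least geometrically, Theorem~\ref{thm:conv}(b) applies.

The property in~\cite[\S4.3]{Ram15} is defined as follows. Given
$R\geq1$, let $k_1<k_2<\cdots$ be the indices $k\geq0$ with
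$a_{k+1}>R$, let $k_0=-1$, and put
\[
  B_m=\left[q_{k_{m-1}+1}-Rq_{k_{m-1}},\,q_{k_m}\right]\cap\NN,
  \qquad S_m=\sum_{j=1}^m\sum_{L\in B_j}L.
\]
Then $x$ has the bounded ratio property if
$\sum_m(q_{k_m+1}-Rq_{k_m})/S_m$ converges for some $R$. Now
$S_m\leq\sum_{j=1}^m q_{k_j}^2\leq3q_{k_m}^2$ and $\sum_n1/q_n<\infty$,
so this property implies $\sum_m q_{k_m+1}/q_{k_m}^2<\infty$. At every
other index, $q_{n+1}/q_n^2\leq(R+1)/q_n$. Hence
$\sum_nq_{n+1}/q_n^2$ converges, and Theorem~\ref{thm:conv}(b) applies
for all $d\geq2$.

\section{Proof of the extension to manifolds}\label{sec:manifolds}

Here Lemma~\ref{lem:dirichlet} is replaced by the linear forms
theorem~\cite[Appendix~B]{Cas57}.

\begin{mt}
  Let $L_0,\dots,L_d$ be linear forms on $\RR^{d+1}$ with determinant
  $\pm1$, and let $c_0,\dots,c_d>0$ have product $1$. Then some non-zero
  integer vector satisfies $\abs{L_0}\leq c_0$ and $\abs{L_i}<c_i$ for
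  $1\leq i\leq d$.
\end{mt}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:manifolds}}]
  Locally, and after permuting coordinates, the manifold is the graph
  of a $C^2$ map over a box. By Fubini's theorem it is enough to treat a
  curve $\gamma(y)=(\bff(y),y)$, with $y$ in a compact interval $J$ of
  length at most $1$ and $\bff$ of class $C^2$ near $J$. Using a
  cut-off, we may assume that $\bff:\RR\to\RR^{d-1}$ is $C^2$ with
  $\abs{\bff'},\abs{\bff''}\leq K$. For an approximating function
  $\psi\leq1$, let
  \[
    F=\left\{y\in J:\norm{q\gamma(y)}\geq(2K+1)\psi(q)
      \textrm{ for all }q\in\NN\right\}.
  \]
  We will show that $m_1(F)\sum_{q\leq M}\psi(q)^d\leq7d$ for all $M$.
  Applied to the functions $\min\{\psi/(2K+1),1/n\}$, this gives the
  theorem exactly as Proposition~\ref{prop:main} gave
  Theorem~\ref{thm:div}.

  Again set $\psi(q)=0$ for $q>M$. Call $(p,q)\in\ZZ\times\NN$
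  \emph{admissible} if $p/q$ is within $1$ of $J$ and
  $\norm{q\bff(p/q)}<(K+1)\psi(q)$. By the mean value theorem, the open
  interval with center $p/q$ and radius $\psi(q)/q$ then misses $F$. Let
  the gaps $G$ be the components of the union of these intervals, and
  let $q_G$ be the least $q$ among admissible pairs with $p/q\in G$.
  The gaps lie within $2$ of $J$, so $\sum_G2\psi(q_G)/q_G\leq5$.

  Let $0<t<1$, define $N(t)$ as before, and suppose that
  $t^{d-1}N(t)\geq t^{-1/2}$. Then $\eta=1/(t^{d-1}N(t))$ satisfies
  $\eta^2\leq t<1$. For $y\in F$, Minkowski's Theorem gives a non-zero
  $(q,p,\br)\in\ZZ\times\ZZ\times\ZZ^{d-1}$ with
  \[
    \abs{q}\leq N(t),\qquad \abs{qy-p}<\eta,\qquad
    \abs{q\bff(y)+(p-qy)\bff'(y)-\br}<t.
  \]
  If $q=0$, then $p=0$ and so $\br=\boldsymbol{0}$. After a change of
  sign, therefore, $q\geq1$. By Taylor's theorem,
  \[
    \abs{q\bff(p/q)-\br}<t+K\eta^2\leq(K+1)t<(K+1)\psi(q),
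  \]
  so $(p,q)$ is admissible. The gap $G$ containing $p/q$ has
  $q_G\leq q$. Hence $\psi(q_G)>t$, and $y$ lies outside $G$ but within
  $\eta/q_G$ of it. As in~\eqref{eqn:key}, we obtain
  \[
    m_1(F)\,t^{d-1}N(t)\leq t^{-1/2}+\sum_{G\,:\,\psi(q_G)>t}\frac{2}{q_G},
  \]
  and this holds trivially when $t^{d-1}N(t)<t^{-1/2}$. Integration
  over $0<t<1$ gives $m_1(F)\sum_{q\leq M}\psi(q)^d/d\leq2+5$, as
  required.
\end{proof}

\end{document}
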